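\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{A Weyl law for the Gutt--Hutchings capacities of four-dimensional convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\rot}{\operatorname{rot}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
The Gutt--Hutchings capacities $c_k$ of a convex body grow linearly in $k$. Whether $c_k/k$ converges is a question going back to Ekeland and Hofer. We prove that it converges for every convex body in $\R^4$, with the optimal error bound: the limit $c_\infty$ satisfies $kc_\infty\le c_k\le(k+1)c_\infty$ for all $k$. The proof concentrates the contact form on a fibered link, and then simplifies this link repeatedly, using the singular orbits of the Nielsen--Thurston representative of its monodromy.
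\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Gutt--Hutchings capacities}

A {\em star-shaped domain\/} is a compact domain $X\subset\R^4=\C^2$ whose boundary is smooth and transverse to the radial vector field. The standard Liouville form restricts to a contact form on $\partial X$. Using $S^1$-equivariant symplectic homology, Gutt and Hutchings \cite{gh} defined numbers
\[
0<c_1(X)\le c_2(X)\le\cdots<\infty .
\]
We need only the following facts about them, all from \cite[\S1]{gh}.
\begin{description}
\item{(Monotonicity)} If $X$ embeds symplectically into $X'$, then $c_k(X)\le c_k(X')$.
\item{(Conformality)} $c_k(rX)=r^2c_k(X)$ for $r>0$.
\item{(Reeb orbits)} If $\partial X$ is nondegenerate, then $c_k(X)$ is the action $\A(\gamma)$ of a closed Reeb orbit $\gamma$ with Conley--Zehnder index $2k+1$.
\item{(Toric values)} For the cube $P(a)=\{\max_i\pi|z_i|^2\le a\}$ and the union of cylinders $N(a)=\{\min_i\pi|z_i|^2\le a\}$,
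\[
c_k(P(a))=ka,\qquad c_k(N(a))=(k+1)a .
\]
\end{description}
Here the capacities are extended by approximation to nonsmooth and unbounded domains, in particular to all convex bodies. Closed orbits are allowed to be multiply covered throughout the paper.

For convex bodies, Matijevi\'c \cite{ma} showed that the $c_k$ agree with the min-max values that Ekeland and Hofer \cite{eh} defined from Clarke's dual functional. Gutt and Ramos \cite{gr} compare them with the Ekeland--Hofer capacities.

\subsection{The Weyl law}

Comparison with balls shows that $c_k(X)/k$ stays between two positive constants. Ekeland and Hofer \cite{eh} studied the interval spanned by the limit points of this sequence, up to normalization, and related it to the ratios of action to mean index of closed characteristics; see also \cite[Ch.~V]{ek}. The basic question is whether this interval is always a point.

The answer is yes for convex and concave toric domains, where there are explicit formulas \cite{gh}. To our knowledge the question has remained open for general convex bodies, even in $\R^4$. Unlike the Weyl law for ECH capacities \cite{cghr}, the limit cannot be a function of the volume, as ellipsoids already show. We settle the four-dimensional case.

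\begin{theorem}
\label{thm:convex}
For every convex body $X\subset\R^4$ the limit $c_\infty(X)=\lim_{k\to\infty}c_k(X)/k$ exists, and
\begin{equation}
\label{eqn:weyl}
k\,c_\infty(X)\le c_k(X)\le(k+1)\,c_\infty(X)\qquad\text{for all }k\ge1 .
\end{equation}
\end{theorem}

Convexity enters only through the Reeb dynamics. For a closed orbit $\gamma$ of a nonsingular flow on $S^3$, let $\rot(\gamma)$ be the rotation number of the linearized flow along $\gamma$. It is measured in full turns, relative to a global trivialization of the normal bundle of the flow. A contact form is {\em dynamically convex\/} if $\rot(\gamma)>1$ for all closed Reeb orbits. We say that it has {\em positive rotation\/} if there are constants $a>0$ and $b$ such that, in any time $t\ge0$, the linearized flow turns every nonzero normal vector by at least $at-b$. A smooth convex hypersurface with positive definite second fundamental form has both properties \cite{hwz,hs}.

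\begin{theorem}
\label{thm:main}
If $X\subset\R^4$ is a star-shaped domain whose boundary is dynamically convex and has positive rotation, then $c_\infty(X)$ exists and \eqref{eqn:weyl} holds.
\end{theorem}

\begin{remark}
\label{rmk:closed}
A sequence satisfies \eqref{eqn:weyl} for some constant $c_\infty$ if and only if
\begin{equation}
\label{eqn:pairs}
k\,c_l\le(l+1)\,c_k\qquad\text{for all }k,l\ge1 .
\end{equation}
These inequalities pass to limits. Hence Theorem~\ref{thm:main} implies Theorem~\ref{thm:convex}.
\end{remark}

We do not treat higher dimensions, or arbitrary star-shaped domains in $\R^4$.

\subsection{Examples and applications}

\begin{example}
The ball of capacity $a$ has $c_k=\lceil k/2\rceil a$ and $c_\infty=a/2$. It attains the lower bound in \eqref{eqn:weyl} for even $k$, and the upper bound for odd $k$. So neither bound can be improved.
\end{example}

\begin{corollary}
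Let $X\subset\R^4$ be a convex body.
\begin{description}
\item{(a)} $c_k(X)\ge kc_1(X)/2$. In particular, for even $k$ the ball minimizes $c_k/c_1$.
\item{(b)} $-2c_\infty(X)\le c_{k+l}(X)-c_k(X)-c_l(X)\le c_\infty(X)$ for all $k,l$.
\item{(c)} If $\partial X$ is smooth, then for each $k$ it carries a closed characteristic $\gamma_k$ with $k\le\rot(\gamma_k)\le k+1$ and
\[
\left|\frac{\A(\gamma_k)}{\rot(\gamma_k)}-c_\infty(X)\right|\le\frac{c_\infty(X)}{k}.
\]
\end{description}
\end{corollary}

\begin{proof}
Parts (a) and (b) are immediate from \eqref{eqn:weyl}. For (c), take the orbit with action $c_k(X)$ provided by Lemma~\ref{lem:capacity} below.
\end{proof}

Part (b) resembles the quasimorphism property of Hamiltonian spectral invariants on the two-sphere \cite{ep}. That property comes from the quantum product. We use no product structure.

\subsection{The idea of the proof}

Suppose that a contact form can be deformed, without changing its orbits, so that the action of each closed orbit $\gamma$ decreases at the rate $2\rot(\gamma)$. By the Reeb orbits property, $c_k$ then decreases at a rate between $2k$ and $2(k+1)$. If the deformation continues until all actions vanish, we obtain \eqref{eqn:weyl}. For a toric domain, the deformation translates the boundary of the moment image along the diagonal.

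In general there is no such deformation. We first approximate the contact form by one whose differential is concentrated near a weighted link $D$ of closed orbits. Actions then become linking numbers with $D$, and the flow away from $D$ can be changed without affecting the capacities. We replace it by the suspension of the Nielsen--Thurston representative of the monodromy of $D$.

The new flow preserves a line field with finitely many singular orbits. These form a cycle $Z$ with $\lk(\gamma,Z)=2\rot(\gamma)$, so $D-tZ$ is the deformation we want. At $t=1$ we reach another weighted link and start again. Integrality of the weights makes the process stop.

To keep the forms contact, we need all linking numbers to remain positive. Initially this comes from the recent theorem of Hryniewicz and Salom\~ao \cite{hs} that the flows in Theorem~\ref{thm:main} are right-handed. We propagate it by Nielsen theory.

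Several ingredients are adapted from earlier work: contact forms concentrated near a binding \cite{tw}, the relation between action and linking \cite{bhs}, the Hamiltonian smoothing of pseudo-Anosov singularities \cite{cc}, and the persistence of periodic orbits under isotopy \cite{af,hall}.

\subsection{The rest of the paper}

In \S\ref{sec:forms} we extend the capacities to certain limits of contact forms. In \S\ref{sec:links} we reduce Theorem~\ref{thm:main} to a statement about weighted links, Proposition~\ref{prop:links}. The Nielsen--Thurston model is studied in \S\ref{sec:model}, and Proposition~\ref{prop:links} is proved in \S\ref{sec:induction}.

\section{Capacities of limits of contact forms}
\label{sec:forms}

\subsection{Compatible forms}

Every contact form on $S^3$ that occurs below is joined to the standard one by a path of contact forms. By Gray's theorem it comes from a star-shaped domain. This domain is unique up to symplectomorphism, because the group of coorientation-preserving contactomorphisms of $S^3$ is connected \cite{el}. We write $c_k(\lambda)$ for its capacities.

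If $\lambda_s$ is a path of contact forms with Reeb fields $R_s$, then the logarithm of the conformal factor of the Gray isotopy has derivative $\dot\lambda_s(R_s)$. By Monotonicity and Conformality,
\begin{equation}
\label{eqn:gray}
|\log c_k(\lambda_1)-\log c_k(\lambda_0)|\le\int_0^1\max|\dot\lambda_s(R_s)|\,ds .
\end{equation}

Let $\omega$ be a closed, nowhere vanishing $2$-form on $S^3$. By the {\em flow\/} of $\omega$ we mean a vector field $V$ spanning $\ker\omega$, oriented so that $\beta(V)>0$ exactly when $\beta\wedge\omega>0$. A $1$-form $\beta$ is {\em compatible\/} with $\omega$ if $\beta\wedge\omega>0$ and $d\beta$ is pointwise a nonnegative multiple of $\omega$.

\begin{lemma}
\label{lem:capacity}
Let $\beta$ be compatible with $\omega$, and let $d\alpha=\omega$. Then $\beta+\epsilon\alpha$ is a contact form for small $\epsilon>0$, and
\[
c_k(\beta):=\lim_{\epsilon\to0}c_k(\beta+\epsilon\alpha)
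\]
exists and depends only on $\beta$. There is a closed orbit $\gamma$ of $\omega$ with
\begin{equation}
\label{eqn:carrier}
\int_\gamma\beta=c_k(\beta),\qquad k\le\rot(\gamma)\le k+1 .
\end{equation}
\end{lemma}

\begin{proof}
The form $d(\beta+\epsilon\alpha)$ is a positive multiple of $\omega$. So $\beta+\epsilon\alpha$ is contact, with Reeb field $V/(\beta+\epsilon\alpha)(V)$. These fields stay bounded as $\epsilon\to0$, and \eqref{eqn:gray} shows that the limit exists and is positive.

Suppose that $\beta$ is compatible with both $d\alpha_0$ and $d\alpha_1$. Then it is compatible with $d\alpha_s$, where $\alpha_s=(1-s)\alpha_0+s\alpha_1$. Along the path $\beta+\epsilon\alpha_s$ the right side of \eqref{eqn:gray} is $O(\epsilon)$. Thus the limit depends only on $\beta$.

Finally, a nondegenerate orbit of index $2k+1$ has rotation number in $[k,k+1]$. Apply the Reeb orbits property to nondegenerate $C^\infty$-small perturbations of $\beta+\epsilon\alpha$, and pass to the limit by Arzel\`a--Ascoli.
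\end{proof}

We call an orbit satisfying \eqref{eqn:carrier} a {\em carrier\/} of $c_k(\beta)$.

\begin{lemma}
\label{lem:derivative}
Let $\beta_0,\beta_1$ be compatible with the same $\omega$, and put $\beta_s=(1-s)\beta_0+s\beta_1$. Suppose that the pairs $(\int_\gamma\beta_0,\int_\gamma\beta_1)$ form a countable set as $\gamma$ ranges over the carriers of all $c_k(\beta_s)$. Then $c_k(\beta_s)$ is Lipschitz in $s$, and for almost every $s$ there is a carrier $\gamma$ of $c_k(\beta_s)$ with
\[
\frac{d}{ds}c_k(\beta_s)=\int_\gamma(\beta_1-\beta_0).
\]
\end{lemma}

\begin{proof}
The Lipschitz bound follows from \eqref{eqn:gray}. The graph of $c_k(\beta_s)$ is covered by the countably many lines $s\mapsto\int_\gamma\beta_s$. At almost every point where it meets one of these lines, it has the same slope as that line.
\end{proof}

The {\em mean\/} of a $1$-form $\beta$ with respect to an invariant probability measure $\mu$ is $\int\beta(V)\,d\mu$. We will use the following standard fact \cite{sch}, which is proved by averaging along the flow. If every mean of $\beta$ is greater than $c$, then $(\beta+dg)(V)>c$ for some smooth function $g$.

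\subsection{Weighted orbits}
\label{sec:weighted}

A {\em toric region\/} is a thickened torus or solid torus with the standard $T^2$-action, such that the action preserves $\omega$ and the flow is tangent to its orbits. On each torus the flow is linear, and its direction in $H_1(T^2;\R)$ is called the {\em slope}. The region is {\em rigid\/} if the slope is constant and rational.

Let $\Gamma$ be a simple closed orbit in the interior of a rigid region. Choose a thin invariant solid torus around $\Gamma$. Choose a closed $2$-form supported inside it which is a nonnegative multiple of $\omega$ and has integral $1$ on a meridian disk. Let $\beta_\Gamma$ be a primitive of this form.

For closed orbits $\gamma$ outside the solid torus, $\int_\gamma\beta_\Gamma=\lk(\gamma,\Gamma)$. We use this formula to define $\lk(\gamma,\Gamma)$ for orbits inside as well. Since $d\beta_\Gamma$ vanishes on surfaces tangent to the flow, the integral is constant in families of closed orbits. It can therefore be computed from a parallel orbit outside, and it is always rational.

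For a finite sum $D=\sum a_\Gamma\Gamma$ put $\beta_D=\sum a_\Gamma\beta_\Gamma$. If $a_\Gamma\ge0$ and all means of $\beta_D$ are positive, then some $\beta_D+dg$ is compatible with $\omega$. We define
\[
c_k(D)=c_k(\beta_D+dg).
\]
By Lemma~\ref{lem:derivative}, for fixed $\omega$ this number depends only on the function $\gamma\mapsto\lk(\gamma,D)$. For example, in a rigid solid torus an orbit winding $x$ times along the core can be replaced by $x$ times the core.

\begin{lemma}
\label{lem:toric}
Suppose that the flow is toric on all of $S^3$, and that every slope links both core circles positively. Then the numbers $c_k(D)$ satisfy \eqref{eqn:pairs}.
\end{lemma}

\begin{proof}
Average the compatible form over $T^2$. This does not change its integrals over closed orbits, so by Lemma~\ref{lem:derivative} it does not change the capacities. Now add $\epsilon\alpha$, with $\alpha$ invariant. The result is $(u_1d\theta_1+u_2d\theta_2)/2\pi$ plus an exact form that vanishes on the flow. By \eqref{eqn:gray} we can discard the exact form.

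What remains is the contact form on the boundary of the toric domain $X$ with moment curve $(u_1,u_2)$. The normals to this curve are the slopes, so it is the graph of a decreasing function. If it meets the diagonal at $(a,a)$, then $P(a)\subset X\subset N(a)$. Hence $ka\le c_k(X)\le(k+1)a$. Let $\epsilon\to0$.
\end{proof}

\subsection{Smoothing hyperbolic boundary tori}
\label{sec:smoothing}

Consider a flow on a compact three-manifold with the following form near a boundary torus. There are coordinates $(t,r,\vartheta)$ with $0\le r\le r_0$, taken modulo $(t,r,\vartheta)\sim(t+q,r,\vartheta+2\pi j/m)$, in which
\begin{equation}
\label{eqn:collar}
\omega=dr\wedge d\vartheta+dH\wedge dt,\qquad H=b\,r\sin m\vartheta,\qquad b>0 .
\end{equation}
Thus $\dot t=1$, $\dot r=\partial_\vartheta H$ and $\dot\vartheta=-\partial_rH$. This is the real blow-up of an $m$-pronged orbit, with $r$ an area coordinate.

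Given $\delta>0$, choose $0<\delta'<\delta$ and a function $\chi$ with the following properties:
\[
\chi=0\text{ on }[0,\delta'],\qquad 0<\chi'\le1+\delta\text{ for }r>\delta',\qquad\chi(r)=r\text{ for }r\ge\delta .
\]
Define $\omega_\delta$ by replacing $H$ with $b\chi(r)\sin m\vartheta$, at each such boundary torus. The collar $\{r\le\delta'\}$ is then rigid.

\begin{lemma}
\label{lem:smoothing}
\begin{description}
\item{(a)} Fix $T$. For small $\delta$, each closed orbit of $\omega_\delta$ with period at most $T$ either lies in $\{r\le\delta'\}$ or avoids $\{r\le\delta\}$.
\item{(b)} Suppose that all means of a closed $1$-form $\theta$ for $\omega$ are at least $c>0$. For small $\delta$, all its means for $\omega_\delta$ are at least $c/2$.
\end{description}
\end{lemma}

\begin{proof}
(a) Since $|\dot r|\le Cr$, an orbit of period at most $T$ that meets $\{r\le\delta\}$ stays in the collar. Where $r>\delta'$, the coordinate $\vartheta$ is strictly monotone between the zeros of $\sin m\vartheta$, and $r$ is strictly monotone along these zeros. So the orbit lies in $\{r\le\delta'\}$.

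(b) We may assume that $\theta(V)>3c/4$. Average the restriction of $\theta$ to the boundary torus over translations in $t$. This gives a form $\bar\theta=A\,dt+B(\vartheta)\,d\vartheta$, with $A$ constant and $\bar\theta(V)>3c/4$.

In the collar write $\theta=\bar\theta+dg$, and replace $\theta$ by $\bar\theta+d(\psi(r)g)$. Here $\psi$ rises from $0$ to $1$ near $r=0$, with $|r\psi'|$ very small. Since $|\dot r|\le Cr$, the new form still satisfies $\theta(V)>2c/3$, and it equals $\bar\theta$ near the boundary.

Evaluating at a zero of $\sin m\vartheta$ gives $A>3c/4$. The smoothing multiplies $\dot\vartheta$ by $\chi'\in[0,1+\delta]$. By convexity, $\theta$ is at least $c/2$ on the new flow when $\delta$ is small.
\end{proof}

\section{Approximation by weighted links}
\label{sec:links}

\subsection{Positive link forms}

\begin{definition}
A {\em link form\/} is a $1$-form $\beta$, compatible with some $\omega$, such that $d\beta$ is supported in the interiors of disjoint rigid solid tori $N_1,\dots,N_n$. We require the integral $a_i$ of $d\beta$ over a meridian disk of $N_i$ to be a positive integer.
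\end{definition}

Let $L_i$ be the core of $N_i$, let $D=\sum a_iL_i$, and let $E$ be the closure of $S^3\setminus\bigcup N_i$. On $E$ the form $\beta$ is closed and nonsingular, and it represents the class $\lk(\cdot,D)$. So it defines a fibration of $E$ over the circle. Write $|\gamma|=\int_\gamma\beta$.

\begin{definition}
\label{def:positive}
A link form is {\em positive\/} if the following two conditions hold.
\begin{description}
\item{(i)} $\lk(L_i,L_j)>0$ for $i\ne j$, and the orbits on $\partial N_i$ link $L_i$ positively.
\item{(ii)} There is $\kappa>0$ such that for every $T$ there is a flow on $E$ with these properties. It is tangent to $\partial E$ and positively transverse to some fibration in the class $[\beta]$. Its closed orbits with $|\gamma|,|\gamma'|\le T$ satisfy
\[
\lk(\gamma,L_i)\ge\kappa|\gamma|,\qquad
\lk(\gamma,\gamma')\ge\kappa|\gamma||\gamma'|\quad\text{if }\gamma\cap\gamma'=\emptyset .
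\]
\end{description}
\end{definition}

\begin{proposition}
\label{prop:links}
The capacities of a positive link form satisfy \eqref{eqn:pairs}.
\end{proposition}

The rest of this section deduces Theorem~\ref{thm:main} from Proposition~\ref{prop:links}.

\subsection{Right-handedness and equidistribution}

We use two results about Reeb flows.

First, by Hryniewicz--Salom\~ao \cite[Thm.~1.4]{hs}, a dynamically convex contact form with positive rotation has a {\em right-handed\/} Reeb flow. This means that any two ergodic invariant probability measures have positive asymptotic linking number. The self-linking of a closed orbit is defined here by its rotation number in the Seifert framing.

Ghys \cite{ghys} showed that asymptotic linking extends to a continuous bilinear form on the compact convex set of invariant probability measures. For a right-handed flow it is therefore bounded below by a constant $c>0$. In particular, for every simple closed orbit $P$ and every invariant probability measure $\mu$ of the flow blown up along $P$,
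\begin{equation}
\label{eqn:right}
\text{the $\mu$-mean of the class }\lk(\cdot,P)\text{ is at least }c\,\A(P).
\end{equation}

Second, by Irie \cite{irie}, for a $C^\infty$-generic positive function $u$ the contact form $u\lambda$ has {\em equidistributed orbits}. That is, there are finite positive combinations of its closed orbits that converge as currents to $d(u\lambda)$.

\begin{lemma}
\label{lem:approx}
Let $\lambda$ be nondegenerate and right-handed, with equidistributed orbits. Given $K$ and $\epsilon\in(0,1)$, there is a positive multiple $\beta$ of a positive link form such that $|c_k(\beta)-c_k(\lambda)|<\epsilon$ for all $k\le K$.
\end{lemma}

\begin{proof}
Put
\[
v=\int\lambda\wedge d\lambda,\qquad\kappa_0=\min(1,cv/8),\qquad T=(c_K(\lambda)+1)/\kappa_0 .
\]

{\em Step 1: Choosing the link.} Let $D_n\to d\lambda$ be positive combinations of simple closed orbits, with rational weights. The corresponding measures converge to $\lambda\wedge d\lambda$. Hence $\A(D_n)\to v$, and the weight of any fixed orbit tends to zero.

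Let $\gamma$ be a simple closed orbit. Represent $\lk(\cdot,\gamma)$ by a closed form $\theta$ on its complement which is an angular form near $\gamma$. The function $\theta(R)$ is bounded, and continuous away from $\gamma$. Therefore
\[
\lk(\gamma,D_n)\longrightarrow\int\theta\wedge d\lambda=\A(\gamma).
\]
Only finitely many closed orbits have action at most $T+1$. So we can fix $D=D_n=\sum a_iL_i$ such that $\A(D)\ge v/2$, and such that
\begin{equation}
\label{eqn:close}
|\lk(\gamma,D)-\A(\gamma)|<\epsilon/4\qquad\text{whenever }\A(\gamma)\le T+1 .
\end{equation}
By \eqref{eqn:right}, all means of $\lk(\cdot,D)$ on the blow-up along $\bigcup L_i$ are at least $cv/2$.

{\em Step 2: Making the link rigid.} Near $L_i$ there are coordinates in which $d\lambda=dx\wedge dy+dH\wedge dt$. Here $t$ is Reeb time along $L_i$, and $H$ vanishes to second order on $L_i$.

Make a $C^2$-small change of $H$ near $L_i$, after which the flow is linear near $L_i$. If $L_i$ is elliptic, arrange also that its rotation number is rational, so that it has a rigid neighborhood. If $L_i$ is hyperbolic, a linear change of coordinates gives the form \eqref{eqn:collar} with $m=2$. This perturbation is $C^0$-small on the blow-up, so the means stay at least $cv/3$. By nondegeneracy it creates no closed orbits of period at most $T+1/2$.

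Next smooth the hyperbolic orbits as in \S\ref{sec:smoothing}, and blow down again. Now every $L_i$ has a rigid neighborhood. The total change $H'-H$ is $C^1$-small. So $\lambda'=\lambda+(H'-H)\,dt$ is a contact form generating the new flow, and by \eqref{eqn:gray} we can assume that $|c_k(\lambda')-c_k(\lambda)|<\epsilon/2$ for $k\le K$.

By Lemma~\ref{lem:smoothing}(b), all means of $\beta_D$ for the Reeb flow of $\lambda'$ are at least $\kappa_0$. (Orbits in a rigid neighborhood have the same mean as orbits near its boundary.) Let $\beta=\beta_D+dg$ be compatible with $d\lambda'$. A multiple of $\beta$ is a link form.

{\em Step 3: Comparing capacities.} By Lemma~\ref{lem:smoothing}(a), a closed orbit of $\lambda'$ with action at most $T$ is either an unchanged orbit of $\lambda$, or is parallel to a cover of some $L_i$. If the perturbations are small enough, \eqref{eqn:close} gives $|\int_\gamma(\beta-\lambda')|<\epsilon/2$ for all these orbits. Their periods take finitely many values.

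Put $\beta_s=(1-s)\lambda'+s\beta$. As long as $c_k(\beta_s)\le c_K(\lambda)+1$, its carriers have $\lambda'$-action at most $T$. By Lemma~\ref{lem:derivative}, $c_k(\beta_s)$ then changes at a rate less than $\epsilon/2$. So the bound persists up to $s=1$, and $|c_k(\beta)-c_k(\lambda)|<\epsilon$.

{\em Step 4: Positivity.} Condition (i) follows from \eqref{eqn:right}, since the rotation numbers of the $L_i$ have changed only slightly. For (ii), use the original Reeb flow blown up along $\bigcup L_i$, for every $T$. It is transverse to a fibration in the class $\lk(\cdot,D)$, because all means of this class are positive. Also $|\gamma|$ is bounded by a constant times the period of $\gamma$. The two inequalities now follow from \eqref{eqn:right}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Proposition~\ref{prop:links}]
The hypotheses are $C^\infty$-open. Indeed, positive rotation is equivalent to the existence of a time $T$ in which every normal vector makes more than two turns, and this is an open condition. It gives $\rot>1$ for orbits of action at least $T$. For shorter orbits the inequality $\rot>1$ persists by compactness.

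By Remark~\ref{rmk:closed}, we may therefore assume that the contact form is nondegenerate and has equidistributed orbits. It is right-handed by \cite{hs}. Lemma~\ref{lem:approx} and Proposition~\ref{prop:links} now give \eqref{eqn:pairs}.
\end{proof}

\section{The Nielsen--Thurston model}
\label{sec:model}

Fix a positive link form $\beta$. Let $\Sigma$ be a connected fiber of $E$. In this section we assume that $\chi(\Sigma)<0$.

\subsection{Construction of the model}

By the Nielsen--Thurston classification \cite{th}, the monodromy is isotopic to a map $g$ which is periodic or pseudo-Anosov on each of finitely many {\em pieces\/} of negative Euler characteristic. On the annuli between the pieces, and along $\partial\Sigma$, the map $g$ is a linear twist. We choose the twists along $\partial\Sigma$ so that the isotopy is relative to the boundary. No power of $g$ exchanges the two sides of an annulus, since $S^3$ contains no Klein bottle.

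In the suspension of $g$, blow up the singular orbits of the pseudo-Anosov pieces and insert solid tori. Also separate off invariant neighborhoods of the exceptional fibers of the periodic pieces. This decomposes $S^3$ into {\em blocks\/} and toric regions, as follows.
\begin{itemize}
\item A {\em pseudo-Anosov block\/} is the mapping torus of a pseudo-Anosov map blown up at all its singularities and punctures. Near each boundary torus it has the form \eqref{eqn:collar}.
\item A {\em Seifert block\/} is $B\times S^1$, with the flow along the circles, where $B$ is a compact oriented surface with $\chi(B)<0$.
\item The remaining regions are toric. They are thickened tori between blocks, solid tori containing the $N_i$, and rigid solid tori around the singular orbits and exceptional fibers.
\end{itemize}

On a boundary torus $T$ of a block, all simple closed orbits have the same class $\alpha_T$. We give the adjacent toric region a rigid collar of slope $\alpha_T$. Across a toric region the slope turns monotonically between its values at the two ends, staying in the half-plane where $\beta>0$.

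Each piece has an invariant area form, and these forms extend across the toric regions. After the smoothing of \S\ref{sec:smoothing} we obtain a closed nonvanishing $2$-form $\omega_\delta$ on $S^3$. Its flow is transverse to the fibers in $E$ and is the original flow on the $N_i$. Thus $\beta$ is compatible with $\omega_\delta$, and
\begin{equation}
\label{eqn:start}
c_k(\beta)=c_k(D)\quad\text{computed for }\omega_\delta .
\end{equation}
We parametrize the flow by $\beta(V)=1$.

A {\em model orbit\/} is a closed orbit of a Seifert block or a toric region, or a closed orbit in the interior of an unsmoothed pseudo-Anosov block. By Lemma~\ref{lem:smoothing}(a), when $\delta$ is small, every closed orbit of $\omega_\delta$ of bounded period is a model orbit or is parallel to one in a rigid collar.

The {\em marked orbits\/} are the cores of the solid tori, together with one orbit in the rigid collar next to each $T$. We denote the latter by $\alpha_T$ as well.

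\subsection{Positivity of the model}

A torus in $S^3$ has two sides, each with first homology $\Z$. For curves $a$ and $b$ on opposite sides,
\begin{equation}
\label{eqn:xy}
\lk(a,b)=x(a)\,y(b),
\end{equation}
where $x$ and $y$ are suitable identifications of these homology groups with $\Z$. We may change the signs of $x$ and $y$ simultaneously. If the first side is a solid torus, we take $x$ to be the winding number along its core, so that $y$ is the linking number with the core.

\begin{lemma}
\label{lem:positive}
There is $\kappa'>0$ such that the following hold.
\begin{description}
\item{(a)} Disjoint model orbits satisfy $\lk(\gamma,\gamma')\ge\kappa'|\gamma||\gamma'|$. In each toric region, $x$ and $y$ are positive on all slopes, after a choice of sign.
\item{(b)} For each marked orbit $\Gamma$ and all small $\delta$, every mean of $\beta_\Gamma$ for $\omega_\delta$ is at least $\kappa'$.
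\end{description}
\end{lemma}

\begin{proof}
Put $g$ in the standard form of Jiang--Guo \cite[\S3]{jg}, in which the boundary circles of the pieces are rotated rigidly. We use the following results from there.
\begin{itemize}
\item The fixed point set of any lift of $g^N$ to the universal cover is connected. In particular, the Nielsen classes of $g^N$ are the components of its fixed point set.
\item Suppose that $g^N$ is the identity on the periodic pieces. A component of its fixed point set which meets a piece, and at which all prongs are preserved, has negative index.
\item An isolated fixed point of $g^N$ in the interior of a periodic piece has index $1$.
\end{itemize}
Call a closed orbit of the suspension of $g$ {\em principal\/} if it lies over a piece, boundary included. Call two principal orbits {\em parallel\/} if they lie in the same component of the suspended fixed point set of some $g^N$.

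{\em Step 1: Orbits that are not parallel.} Let $\gamma,\gamma'$ be principal and not parallel. Choose $N$ so that both give fixed points of $g^N$ in classes of negative index. By passing to covers, assume that both orbits meet $\Sigma$ exactly $N$ times.

Take the flow in Definition~\ref{def:positive}(ii) for $T=|\gamma|$. Fibrations of $E$ in the same class are isotopic. So there is an isotopy $f_s$ from $f_0=g$ to the return map $f_1$ of this flow, and the suspensions form a continuous family of flows on $E$.

Let $\mathbf x_s,\mathbf y_s$ be the Nielsen classes of $f_s^N$ that continue those of $\gamma,\gamma'$. The set
\[
F=\{(s,u,u')\mid u\in\mathbf x_s,\ u'\in\mathbf y_s\}
\]
is open and closed in the fixed point set of the homotopy $f_s^N\times f_s^N$. For $(s,u,u')\in F$, the orbits through $u$ and $u'$ are disjoint. Otherwise a power of $f_s$ would take $\mathbf x_s$ to $\mathbf y_s$, and $\gamma,\gamma'$ would be parallel.

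The linking number of these two orbits is therefore a locally constant function on $F$. At $s=0$ it is constant, equal to $\lk(\gamma,\gamma')$, because $\mathbf x_0\times\mathbf y_0$ is connected. Consider the part of $F$ where it takes this value. Its fixed point index at $s=0$ is the product of two nonzero indices, so it is nonempty at $s=1$. Hence
\begin{equation}
\label{eqn:forced}
\lk(\gamma,\gamma')\ge\kappa|\gamma||\gamma'| .
\end{equation}
The same argument with a single class gives $\lk(\gamma,L_i)\ge\kappa|\gamma|$ for every principal orbit.

{\em Step 2: Parallel orbits.} Distinct parallel orbits lie in one of finitely many sets $P$, each a torus or a connected Seifert manifold fibered by orbits. The ratio $\lk(\gamma,\gamma')/|\gamma||\gamma'|$ is the same for all pairs of distinct fibers of $P$. We must show that it is positive.

Each component of $S^3\setminus P$ contains either some $L_i$ or a principal orbit. Suppose that there are at least two components. Choose such curves $a,b$ in different components, and a regular fiber $\phi$ on the boundary torus of the component containing $a$. By Step 1 and Definition~\ref{def:positive}(i), the numbers
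\[
x(a)y(b),\qquad x(a)y(\phi),\qquad x(\phi)y(b)
\]
are positive. So $x(\phi)y(\phi)>0$, and this is the linking number of two regular fibers.

Otherwise $P$ has just one boundary torus. Its base is then a disk with at least two cone points. Let $e_1,e_2$ be two exceptional fibers, meeting $\Sigma$ in $n_1$ and $n_2$ points. They give isolated fixed points of $g^{n_1}$ and $g^{n_2}$, of index $1$. Repeat Step 1 with $f_s^{n_1}\times f_s^{n_2}$.

We only have to check that the two orbits never coincide. If they did, then $e_1$ and $e_2$ would be freely homotopic in $E$ to powers of a single loop. This loop defines a lift $\tilde g$ of a power of $g$. For $i=1,2$, some power $\tilde g^{m_i}$ has exactly one fixed point, and this point lies over $e_i$. Since $\tilde g$ commutes with $\tilde g^{m_i}$, it fixes both points. Then $\tilde g^{m_1}$ has two fixed points, a contradiction. Thus $\lk(e_1,e_2)>0$.

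After decreasing $\kappa$, inequality \eqref{eqn:forced} now holds for all pairs of disjoint principal orbits.

{\em Step 3: Toric regions.} Consider a thickened torus whose end slopes are $\alpha$, on the side of $x$, and $\alpha'$. By Steps 1 and 2, the numbers $x(\alpha)y(\alpha)$, $x(\alpha)y(\alpha')$ and $x(\alpha')y(\alpha')$ are positive. So we can choose the sign to make $x$ and $y$ positive on both end slopes, and hence on all slopes.

In the solid torus around $L_i$, Step 1 gives $y(\alpha_T)=\lk(\alpha_T,L_i)>0$. Step 2 then gives $x(\alpha_T)>0$. The slope of $N_i$ is covered by Definition~\ref{def:positive}(i). Around an exceptional fiber, $x(\alpha_T)>0$ by construction, and $y(\alpha_T)>0$ by Step 2.

For a singular orbit $e$ we use Fried's description of homology directions \cite{fried}. In a pseudo-Anosov block, the asymptotic homology class of every invariant probability measure lies in the closed convex hull of the classes $[\gamma]/|\gamma|$ of interior closed orbits. Applying this to $\alpha_T$ and using \eqref{eqn:forced}, we get $y(\alpha_T)=\lk(\alpha_T,e)>0$. Again $x(\alpha_T)>0$ by construction.

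By \eqref{eqn:xy} and compactness of the set of slopes, the inequality in (a) holds for two orbits in the same toric region. An orbit in a toric region is homologous, within that region, to a positive multiple of the core or to a nonnegative combination of the end slopes. Linking with curves outside the region is linear in this homology class. So all remaining cases of (a) reduce to pairs of principal orbits and components $L_i$.

{\em Step 4: Means.} It suffices to prove (b) for ergodic measures. In a Seifert block or toric region, such a measure is carried by a closed orbit or by an invariant torus of irrational slope, and (a) applies. On an unsmoothed pseudo-Anosov block the form $\beta_\Gamma$ is closed. Its means there have a positive lower bound, by (a) and Fried's result. Lemma~\ref{lem:smoothing}(b) gives the bound for $\omega_\delta$.
\end{proof}

\subsection{Rotation numbers as linking numbers}

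We assign an integer $p_T\ge0$ to each boundary torus of each block. For a pseudo-Anosov block, $p_T$ is the number of closed orbits on $T$ traced out by the unstable prongs. For a Seifert block $B\times S^1$, we allow any choice with
\begin{equation}
\label{eqn:ph}
\sum_{T\subset\partial B\times S^1}p_T=-2\chi(B).
\end{equation}
Define a combination of marked orbits by
\[
Z=2\sum(\text{cores of the solid tori})-\sum_Tp_T\,\alpha_T .
\]

\begin{lemma}
\label{lem:rot}
Every model orbit satisfies $\lk(\gamma,Z)=2\rot(\gamma)$.
\end{lemma}

\begin{proof}
We construct a line field in the normal bundle of the flow, singular only along the marked orbits. On a pseudo-Anosov block we use the unstable line field. On a toric region, away from the collars, we use the line field tangent to the tori. It has index $1$ at each core.

The orbit space of the rigid collar next to $T$ is an annulus. There we pull back a line field with a single singularity, at $\alpha_T$, of index $-p_T/2$.

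For a pseudo-Anosov block this is exactly the index needed to join the two line fields. Indeed, in a page, a boundary circle with $m$ prongs has index $1-m/2$, while the field tangent to the circles has index $1$. The annulus between them must therefore carry index $-m/2$, and it covers the orbit space with degree $m/p_T$.

For a Seifert block, \eqref{eqn:ph} is the Poincar\'e--Hopf condition for the line fields on the annuli to extend over $B$ without singularities. We pull back such an extension.

In a global trivialization, the line field is a map from the complement of the marked orbits to $\R P^1$. Its degree on the meridian of a marked orbit is twice the index, which is the coefficient of that orbit in $Z$. So its degree along any loop $\gamma$ is $\lk(\gamma,Z)$. Along an unmarked model orbit the line field is invariant under the linearized flow, and hence this degree is $2\rot(\gamma)$. The formula for marked orbits follows by comparison with nearby parallel orbits.
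\end{proof}

\subsection{Untwisting}

Let $N$ be one of the solid tori, with boundary $T$. To {\em untwist\/} $N$ is to replace the flow inside its collar by the rigid flow of slope $\alpha_T$. This is possible because $x(\alpha_T)>0$. Lemmas~\ref{lem:positive} and \ref{lem:rot} remain valid after untwisting, with the same proofs. Here we parametrize the new flow on $N$ in any fixed way and let $|\gamma|$ denote the period.

\begin{lemma}
\label{lem:untwist}
Let $D'$ be a nonzero, nonnegative combination of marked orbits in which the core of $N$ has weight zero. Then untwisting $N$ does not change $c_k(D')$.
\end{lemma}

\begin{proof}
Choose a compatible form $\beta'=\beta_{D'}+dg'$, using Lemma~\ref{lem:positive}(b). Let $N'\subset N$ be an invariant solid torus whose boundary lies in the rigid collar, such that $\beta'$ is closed near $N'$. Near $N'$ write
\[
\beta'=A\,d\varphi+dh,
\]
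where $\varphi$ is the longitudinal angle. The constant $A$ is positive, since the core has positive period.

Replace $h$ by $\psi h$, where $\psi$ is an invariant cutoff function vanishing on $N'$. Because $\psi$ is constant along the flow, the resulting form is still positive on the flow. It differs from $\beta'$ by an exact form and equals $A\,d\varphi$ on $N'$. So it is compatible with the untwisted flow too, and Lemma~\ref{lem:capacity} applies.
\end{proof}

\section{The induction}
\label{sec:induction}

\subsection{Subtracting the singular cycle}

We keep the notation of \S\ref{sec:model}. Let $N$ be a solid torus with boundary $T$. Let $a_N$ be the weight of its core in $D$, which is zero unless the core is some $L_i$. Write $x_T=x(\alpha_T)\ge1$, and define
\[
w_N(t)=a_N+t\,(p_Tx_T-2).
\]

We define a family $D_t$ which starts at $D$ and moves with velocity $-Z$. In $N$, the core has weight $a_N-2t$ and $\alpha_T$ has weight $tp_T$, until the time $t=a_N/2$. At that time we untwist $N$ and replace $\alpha_T$ by $x_T$ times the core. From then on the core has weight $w_N(t)$. In a thickened torus, each $\alpha_T$ has weight $tp_T$ at all times. Thus $D_t$ has nonnegative weights as long as every $w_N(t)\ge0$.

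\begin{lemma}
\label{lem:flow}
Fix $K$. Suppose that on $[0,t_*]$ all the $w_N(t)$ are nonnegative and $D_t\ne0$. Then for small $\delta$ and all $k\le K$,
\begin{equation}
\label{eqn:drop}
2k\,t_*\le c_k(\beta)-c_k(D_{t_*})\le2(k+1)\,t_* ,
\end{equation}
and every carrier of $c_k(D_{t_*})$ is a model orbit or is parallel to one.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:positive}(b), the numbers $c_k(D_t)$ are defined. The same lemma gives $c>0$, independent of $t$ and $\delta$, such that $\lk(\gamma,D_t)\ge c|\gamma|$ for all closed orbits. Choose $\delta$ so small that all closed orbits of period at most $(c_K(\beta)+1)/c$ are model orbits or are parallel to them.

By \eqref{eqn:start}, $c_k(D_0)=c_k(\beta)$. By Lemma~\ref{lem:untwist}, $c_k(D_t)$ does not jump at the finitely many untwisting times. Between those times the flow is fixed and $D_t$ is affine in $t$. As long as $c_k(D_t)\le c_K(\beta)+1$, Lemmas~\ref{lem:derivative} and \ref{lem:rot} give, for almost every $t$, a carrier $\gamma$ with
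\[
\frac{d}{dt}c_k(D_t)=-\lk(\gamma,Z)=-2\rot(\gamma)\in[-2(k+1),-2k].
\]
In particular $c_k(D_t)$ decreases, so the bound on it persists. Integrating gives \eqref{eqn:drop}.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition~\ref{prop:links}]
Fix $K$. Call a form or weighted link {\em good\/} if there is a constant $c$ such that $kc\le c_k\le(k+1)c$ for all $k\le K$. It is enough to show that every positive link form $\beta$ is good. By \eqref{eqn:drop}, if $D_{t_*}$ is good with constant $c$, then $\beta$ is good with constant $c+2t_*$.

{\em Step 1: Disks and annuli.} Suppose that $\chi(\Sigma)\ge0$. The monodromy is isotopic relative to the boundary to a rotation of the disk, or to a linear twist of the annulus. So $\beta$ is compatible with a toric flow on $S^3$. Its slopes link both cores positively, by Definition~\ref{def:positive}(i). Lemma~\ref{lem:toric} shows that $\beta$ is good. From now on we assume that $\chi(\Sigma)<0$.

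{\em Step 2: The case where $D_t$ vanishes.} Suppose that the weights stay nonnegative until $D_t$ first becomes zero, at $t=t_0$. For $t$ slightly less than $t_0$, the combination $D_t$ has the same linking numbers as $(t_0-t)Z$. By Lemmas~\ref{lem:flow} and \ref{lem:rot},
\[
c_k(D_t)=2(t_0-t)\rot(\gamma_k),\qquad k\le\rot(\gamma_k)\le k+1,
\]
where $\gamma_k$ is a carrier. So $D_t$ is good, and hence so is $\beta$. In the remaining steps we may assume that $D_t$ does not vanish.

{\em Step 3: Three solid tori.} Suppose that some Seifert block has a pair of pants as its base and is bounded by three solid tori. Then these four regions make up $S^3$, and $x_T$ is the multiplicity of the core as a Seifert fiber.

A Seifert fibration of $S^3$ has at most two exceptional fibers, so some torus has $x_T=1$. Put $p_T=0$ for this torus and $p_T=1$ for the other two. This satisfies \eqref{eqn:ph}.

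The function $w_N$ is decreasing exactly when $x_T=1$. In that case the core is some $L_i$, so $a_N>0$. Let $t_*$ be the first time at which a decreasing $w_N$ vanishes. By then this $N$ has been untwisted, and it carries no weight. Its union with the Seifert block is a rigid thickened torus.

The flow is therefore toric on $S^3$, after multiplying $\omega$ by a positive function if necessary. Its slopes link both cores positively by Lemma~\ref{lem:positive}(a). By Lemma~\ref{lem:toric}, $D_{t_*}$ is good, and so $\beta$ is good.

{\em Step 4: The general case.} Consider any other Seifert block, with base $B$ of genus $h$ and with $b$ boundary components. We have $-2\chi(B)=4h+2b-4\ge b$, unless $B$ is a pair of pants. In the latter case $-2\chi(B)=2$, and at most two of the boundary tori bound solid torus regions. So we can satisfy \eqref{eqn:ph} with $p_T\ge1$ for every $T$ bounding a solid torus region.

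We claim that each $w_N$ is nonnegative on $[0,1]$. There are three cases.
\begin{itemize}
\item If the core is some $L_i$, then $a_N\ge1$ and $p_Tx_T\ge1$.
\item If the core is an exceptional fiber, then $p_T\ge1$ and $x_T\ge2$.
\item If the core is a pseudo-Anosov singular orbit, then $p_Tx_T\ge3$ is its number of prongs.
\end{itemize}
Thus Lemma~\ref{lem:flow} applies with $t_*=1$.

The weights of $D_1$ are nonnegative integers. So a compatible form $\beta'=\beta_{D_1}+dg'$ is a link form, and we check that it is positive. Condition (i) follows from Lemma~\ref{lem:positive}(a).

For (ii), use the flows of the untwisted models $\omega_{\delta_1}$, with $\delta_1$ small depending on $T$. By Lemma~\ref{lem:positive}(b) they are transverse to fibrations in the class $\lk(\cdot,D_1)$. Moreover $\lk(\gamma,D_1)$ is comparable to the period of $\gamma$, uniformly in $\delta_1$. The required inequalities now follow from Lemmas~\ref{lem:smoothing}(a) and \ref{lem:positive}.

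{\em Step 5: Termination.} Suppose that a positive link form $\beta$ is not good. Then Steps 1--3 do not apply to it. Step 4 produces a positive link form $\beta'$ which is not good either, and by \eqref{eqn:drop},
\[
c_1(\beta')\le c_1(\beta)-2 .
\]
Repeating this gives a link form with negative first capacity, which is impossible. Hence every positive link form is good.
\end{proof}

\end{document}
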